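\documentclass[a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Dp}{\mathcal{D}'}
\newcommand{\ob}{\mathfrak{o}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\pa}{\partial}
\newcommand{\lara}[1]{\langle #1\rangle}
\DeclareMathOperator{\Res}{Res}
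\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{{\bf The Ruelle Zeta Function at Zero\\ and the Conley Index}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order at zero of the Ruelle zeta function of an open hyperbolic Reeb flow, in every dimension, for an open and dense set of contact forms. The order is an explicit piecewise linear function of the Betti numbers of the Conley index of the trapped set. When these numbers violate Poincar\'e duality, there are non-closed horizontal resonant forms which no perturbation removes. As an application we compute the order for generic Finsler perturbations of negatively curved manifolds with strictly convex boundary.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The Ruelle zeta function of a hyperbolic flow,
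\[
\zeta(\lambda)=\prod_\gamma\big(1-e^{-\lambda T_\gamma}\big),
\]
is built from the periods of the primitive closed orbits. It continues meromorphically to $\C$ \cite{DG,DG2,DZ16,GLP}, and a program going back to Fried \cite{Fr} aims to express its behaviour at $\lambda=0$ in topological terms. This article concerns the order $\ord_0\zeta$, with poles counted negatively, for \emph{open} systems, in which orbits may escape. Typical examples are basic sets of Reeb flows and geodesic flows on negatively curved manifolds with convex boundary.

In constant curvature the question can be approached through the Selberg zeta function \cite{BO,PP}. In variable curvature it was answered for closed surfaces by Dyatlov and Zworski \cite{DZ17}, and for surfaces with boundary by Hadfield \cite{Ha}, who found the order $1-\chi$ when the Euler characteristic $\chi$ is negative. In higher dimensions the order is not a topological invariant. Ceki\'c, Delarue, Dyatlov and Paternain \cite{CDDP} showed that it can jump when a closed hyperbolic $3$-manifold is perturbed. They conjectured that for a generic contact Anosov flow on a closed manifold $M^{2n+1}$ all horizontal resonant forms at zero are closed and
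\begin{equation}\label{closed}
\ord_0\zeta=\sum_{k=0}^n(-1)^{n-k}(n+1-k)\,b_k(M).
\end{equation}
Genericity with respect to a twisting representation is studied in \cite{HT}. For general open Reeb flows we know of no formula, proved or conjectured.

Our purpose is to supply one. Let $c_k$ be the Betti numbers of the Conley index \cite{Co} of a basic set of a Reeb flow in dimension $2n+1$, and put
\begin{equation}\label{delta}
\delta_k=\sum_{i=0}^k(-1)^{k-i}(c_{2n+1-i}-c_i),\qquad \delta_k^+=\max(\delta_k,0).
\end{equation}
We prove (Theorem \ref{main}) that for an open and dense set of contact forms
\begin{equation}\label{formula}
\ord_0\zeta=\sum_{k=0}^n(-1)^{n-k}\big((n+1-k)\,c_k+\delta_k^+\big).
\end{equation}
The numbers $\delta_k$ measure the failure of Poincar\'e duality. Because of them, the direct analogues of \eqref{closed} and of the closedness assertion are false for open systems.

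The main difficulty is the following. As in \cite{CDDP}, the first variation of a resonance is a product of a resonant and a coresonant form. Such a product may vanish for algebraic reasons. Even for scalar distributions, information on supports of the kind obtained in \cite{We} does not by itself prevent vanishing \cite{De}. We therefore use variations of high order, supported in $r$ thin tubes which follow a closed orbit for a long time. The orbits that cross a tube once contribute a diagonal polynomial in the $r$ amplitudes of the perturbation. Up to a small error, everything else is a sum of products of polynomials of lower degree, and the number of products does not depend on $r$. For large $r$ the two contributions cannot cancel.

Section 1 collects the facts on resonant forms that we need and describes their dependence on the contact form. In Section 2 we bound the multiplicities from below, and show that if the bound is missed on an open set of contact forms, then a product of resonant and coresonant forms vanishes persistently. Section 3 proves that this is impossible. Section 4 contains the main theorem, the application to manifolds with boundary, and examples. Our perturbations are perturbations of the contact form. For geodesic flows this means Finsler metrics; genericity among Riemannian metrics is not addressed.

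\section{Basic notions: open systems and resonant forms}

Our references are \cite{FH} for hyperbolic sets, \cite[Chapter 8]{Ho} for wave front sets, and \cite{DG} for resonances of open systems.

\subsection{Admissible contact forms}

Let $M$ be a compact manifold of dimension $2n+1\ge3$ with interior $M^\circ$ and boundary defining function $\rho$. Let $\ob$ be a flat real line bundle over $M$ with holonomy in $\{\pm1\}$. For a contact form $\alpha$ we denote by $X$ its Reeb field, by $\varphi_\tau$ the flow, and we put
\[
H=\ker\alpha,\qquad \Gamma_\pm=\{z:\ \varphi_\tau z\in M\text{ whenever }\mp\tau\ge0\},\qquad\Lambda=\Gamma_+\cap\Gamma_-.
\]

\begin{definition}
The form $\alpha$ is \emph{admissible} if
\begin{itemize}
\item[(i)] $X^2\rho<0$ at all points of $\pa M$ where $X\rho=0$;
\item[(ii)] $\Lambda$ is a basic set, that is, hyperbolic and transitive with dense closed orbits;
\item[(iii)] along closed orbits, $\ob$ has the holonomy of the orientation bundle of the stable bundle.
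\end{itemize}
We set $\pa_\mp M=\{z\in\pa M:\pm X\rho\ge0\}$ and $c_k=\dim H^k(M,\pa_-M;\ob)$.
\end{definition}

Contact forms carry the $C^\infty$ topology. By structural stability, admissibility is an open condition. The numbers $c_k$ are locally constant, since by (i) the set $\pa_-M$ moves by an isotopy. They are the Betti numbers of the Conley index of $\Lambda$ for the reversed flow.

\begin{remark}\label{block}
Every locally maximal basic set $\Lambda$ of a Reeb flow has such a neighborhood $M$; the following construction is in the spirit of \cite{WY}. Cut off $X$ away from $\Lambda$. Take a smooth $g\ge0$, constant outside a compact set, whose zero set $W$ is a small isolating neighborhood of $\Lambda$. For large $c$ the function $V=\int_\R e^{-c|\tau|}g\circ\varphi_\tau\,d\tau$ is $C^2$, vanishes exactly on $\Lambda$, and satisfies $X^2V=c^2V$ on $W$. A small regular sublevel set of a smooth $C^2$-approximation of $V$ satisfies (i) and (ii). A continuous extension of the stable bundle to $W$ provides $\ob$.
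\end{remark}

For real $f$ let $Y[f]$ be the contact vector field with $\alpha(Y[f])=f$. Then $[X,Y[f]]=Y[Xf]$. The \emph{conformal class} of $\alpha$ consists of its multiples by positive smooth functions. Within it we use the families
\begin{equation}\label{family}
\alpha_t=\Big(1+\sum_j t_jf_j\Big)^{-1}\alpha,\qquad X_t=X+\sum_jt_jY[f_j],
\end{equation}
with finitely many small parameters $t_j$; here $X_t$ is the Reeb field of $\alpha_t$.

\subsection{Bounded sequences of currents}

Forms and currents are defined on $M^\circ$ and take values in $\ob\otimes\C$. Let $E_+^*$ over $\Gamma_+$ and $E_-^*$ over $\Gamma_-$ be the conormal bundles of the weak unstable and the weak stable leaves. We denote by $\A_\pm$ the space of currents which vanish near $\pa_\mp M$ and have wave front set in $E_\pm^*$. If $u\in\A_+$ and $v\in\A_-$, then $u\wedge v$ is a well-defined current with compact support.

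For a sequence of currents we write $u_j=O_+(1)$ if, finitely many terms being ignored,
\begin{itemize}
\item[(a)] the $u_j$ are bounded in $\Dp$ and vanish in a fixed neighborhood of $\pa_-M$;
\item[(b)] for each compactly supported pseudodifferential operator $A$ with $\WF(A)\cap E_+^*=\emptyset$ there is $j_0$ such that $(Au_j)_{j\ge j_0}$ is bounded in $C^\infty$.
\end{itemize}
We write $u_j=O_+(a_j)$ if $u_j/a_j=O_+(1)$, and define $O_-$ symmetrically. Differential operators with coefficients bounded in $C^\infty$ preserve these classes. If $u_j=O_+(1)$ and $v_j=O_-(1)$, then $\int u_j\wedge v_j$ is bounded. If moreover $u_j\to u$ in $\Dp$, then $u\in\A_+$ and $\int u_j\wedge v\to\int u\wedge v$ for all $v\in\A_-$.

A family $u(t)$ \emph{has an expansion} if there are $u_\mu\in\A_+$ such that, for every $\ell$ and along every sequence $t\to0$,
\[
u(t)=\sum_{|\mu|\le\ell}t^\mu u_\mu+O_+(|t|^{\ell+1}).
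\]
We use the same term with the sign $-$, and for scalar functions.

\subsection{Resonant forms}

Let $\Phi_\tau$ be the lift of the flow to $T^*M$. We use the following results of Dyatlov and Guillarmou \cite[Theorems 1, 2, 4 and Lemmas 1.10, 1.11, 3.5]{DG}.
\begin{itemize}
\item[(R1)] As $\tau\to\infty$, $\Phi_{-\tau}$ contracts $E_+^*$ exponentially. Covectors $\xi\notin E_+^*$ over $\Gamma_+$ with $\xi(X)=0$ are expanded without bound and their directions tend to $E_-^*|_\Lambda$, locally uniformly.
\item[(R2)] The operator $\int_0^\infty e^{-\lambda\tau}\varphi_{-\tau}^*\,d\tau:C_c^\infty\to\Dp$ continues meromorphically to $\C$. Its residue $\Pi$ at $0$ is a projection of finite rank, with kernel supported in $\Gamma_+\times\Gamma_-$ and $\WF'(\Pi)\subset E_+^*\times E_-^*$. The constant term $R$ of its Laurent series at $0$ has $\WF'(R)$ contained in the union of the diagonal, the set $\{(\Phi_\tau\xi,\xi):\tau\ge0,\ \xi(X)=0\}$, and $E_+^*\times E_-^*$.
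\item[(R3)] Let $C^k$ be the range of $\Pi$ on \emph{horizontal} $k$-forms, those with $\iota_Xu=0$. Then $\dim C^k$ is the residue at $0$ of the meromorphic continuation of
\[
\sum_\gamma T_\gamma^\sharp e^{-\lambda T_\gamma}\,\ob(\gamma)\,\frac{\tr\bigwedge^k\mathcal P_\gamma}{|\det(1-\mathcal P_\gamma)|}.
\]
The sum is over all closed orbits, $T_\gamma^\sharp$ is the primitive period, $\ob(\gamma)$ the holonomy, and $\mathcal P_\gamma=d\varphi_{-T_\gamma}|_H$.
\end{itemize}
The sign of $\det(1-\mathcal P_\gamma)$ is $(-1)^n\ob(\gamma)$, so (R3) gives
\begin{equation}\label{order}
\ord_0\zeta=\sum_{k=0}^{2n}(-1)^{n-k}\dim C^k.
\end{equation}

By strict convexity, the closure of the backward orbit of a compact subset of $M^\circ$ meets $\pa M$ only in $\pa_-M$. Hence $R$ and $\Pi$ can be applied to forms which vanish near $\pa_-M$, and they preserve this property. By the cone criterion, the backward orbit of a compact set of directions disjoint from $E_+^*$ does not accumulate on $E_+^*$. It follows from (R2) and \cite[Theorem 8.2.13]{Ho} that $R$ and $\Pi$ preserve $\A_+$ and $O_+(1)$. They commute with $d$, $\iota_X$ and all invariant bundle maps, and
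\begin{equation}\label{RL}
R\Lie_X=\Lie_XR=1-\Pi .
\end{equation}
The range $\Res=\Res(\alpha)=\bigoplus\Res^k$ of $\Pi$ consists of the elements of $\A_+$ annihilated by a power of $\Lie_X$. They are supported in $\Gamma_+$, and $\Res^k=C^k\oplus\alpha\wedge C^{k-1}$. The corresponding objects for $-\alpha$ are called coresonant and carry a subscript $*$. The projection $\Pi_*$ is the transpose of $\Pi$, so $\int u\wedge v$ is a perfect pairing between $\Res$ and $\Res_*$.

The next argument is that of Dang and Rivi\`ere \cite{DR} and \cite[Lemma 2.1]{DZ17}, with support conditions added.

\begin{proposition}\label{cohom}
The cohomology of $(\Res,d)$ has dimension $c_k$ in degree $k$.
\end{proposition}

\begin{proof}
By \eqref{RL}, $1-\Pi=d(\iota_XR)+(\iota_XR)d$, so $\Res$ and $\A_+$ have the same cohomology. By de Rham's theorem with supports, the smooth forms vanishing near $\pa_-M$ compute $H^\bullet(M,\pa_-M;\ob\otimes\C)$, and their inclusion into the currents vanishing near $\pa_-M$ is an isomorphism in cohomology. Their inclusion into $\A_+$ is therefore injective in cohomology. To see that it is surjective, let $G$ be a proper parametrix of a Hodge Laplacian with kernel supported close to the diagonal. If $u\in\A_+$ is closed, then $d^*Gu\in\A_+$ and $u-dd^*Gu$ is smooth.
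\end{proof}

\subsection{Dependence on the contact form}

For Anosov flows, perturbation theory is developed in \cite{GB} and \cite{CDDP}. We prove the version needed here directly. The operators $R$ and $\Pi$ always refer to the unperturbed form $\alpha$, and $e$ is a basis of $\Res(\alpha)$, written as a row.

\begin{proposition}\label{pert}
\leavevmode
\begin{itemize}
\item[(i)] For $\alpha'$ near $\alpha$ the map $\Pi:\Res(\alpha')\to\Res(\alpha)$ is injective. In particular $\dim\Res^k$ is upper semicontinuous.
\item[(ii)] When this map is bijective, let $e(\alpha')$ be the basis with $\Pi e(\alpha')=e$. Then $e(\alpha')=O_+(1)$ and $e(\alpha')\to e$ as $\alpha'\to\alpha$.
\item[(iii)] If $\dim\Res(\alpha_t)$ is constant along a family \eqref{family}, then $e(\alpha_t)$ has an expansion.
\end{itemize}
\end{proposition}

The proof rests on a uniform form of the radial estimates of \cite{DG,DZ16}.

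\begin{lemma}\label{compact}
Let $\alpha_j\to\alpha$, and let $0\ne u_j\in\Res(\alpha_j)$ satisfy $\Lie_{X_j}^qu_j=0$ for a fixed $q$. After multiplication by suitable constants, $u_j=O_+(1)$ and every limit point of $(u_j)$ in $\Dp$ is a nonzero element of $\Res(\alpha)$.
\end{lemma}

\begin{proof}
The vector $U_j=(\Lie_{X_j}^iu_j)_{0\le i<q}$ solves $\Lie_{X_j}U_j=JU_j$ with a fixed matrix $J$. Hence
\begin{equation}\label{transport}
U_j=e^{\tau J}(\varphi^j_{-\tau})^*U_j .
\end{equation}
For large $j$ the support and the wave front set of $U_j$ lie in any given neighborhoods of $\Gamma_+$ and $E_+^*$. Fix $\chi\in C_c^\infty(M^\circ)$ equal to $1$ near $\Lambda$. By \eqref{transport}, each local Sobolev norm of $U_j$ is controlled by the same norm of $\chi U_j$.

We claim that if $A$ has order $0$ and $\WF(A)\cap E_+^*=\emptyset$, then for $j\ge j_0(A)$ and all $m,m'$
\begin{equation}\label{source}
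\|AU_j\|_{H^m}\le C_{m,m'}\|\chi U_j\|_{H^{-m'}} .
\end{equation}
Away from $Z=\{\xi\text{ over }\Gamma_+:\xi(X)=0\}$ this follows from the support property and ellipticity. Enlarging $A$, we may assume that $A=1$ microlocally near $E_-^*|_\Lambda$. By (R1) there is $\tau$ such that $\Phi_{-\tau}$ maps $\WF(A)\cap Z$ into the open set where $A=1$, and more than doubles lengths there. The same holds on a neighborhood, and for the flows of $X_j$ with $j$ large. Egorov's theorem and \eqref{transport} give
\[
\|AU_j\|_{H^m}\le C_\tau2^{-m}\|AU_j\|_{H^m}+C\|AU_j\|_{H^{m-1}}+C\|\chi U_j\|_{H^{-m'}},
\]
with $C_\tau$ independent of $m$. The left side is finite. Taking $m$ large and interpolating proves \eqref{source}.

Next choose $\tau$ such that $\Phi_{-\tau}$ maps $E_+^*$ into the interior of $\{\chi=1\}$ and shrinks lengths by a factor less than $1/2$. We use \eqref{transport} near $E_+^*$ and \eqref{source} elsewhere, and get
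\[
\|\chi U_j\|_{H^{-m}}\le C_\tau2^{-m}\|\chi U_j\|_{H^{-m}}+C\|\chi U_j\|_{H^{-m-1}} .
\]
Fix a large $m$ and normalize $\|\chi U_j\|_{H^{-m-1}}=1$. Then $U_j=O_+(1)$, and $\chi U_j$ is bounded in $H^{-m}$. By Rellich's theorem no limit point $u$ of $(u_j)$ is zero. It lies in $\A_+$ and satisfies $\Lie_X^qu=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pert}]
Put $q=\dim\Res(\alpha)+1$. For a sequence normalized as in Lemma \ref{compact}, $|\Pi u_j|$ is bounded below. So $\Pi$ is injective on $\Res(\alpha')\cap\ker\Lie_{X'}^q$ for $\alpha'$ near $\alpha$. This space then has dimension less than $q$, hence is all of $\Res(\alpha')$. This proves (i), and the same lower bound gives (ii).

For (iii) write $e(t)=e(\alpha_t)$, $Y=X_t-X$ and $\Lie_{X_t}e(t)=e(t)J(t)$, so that $J(t)^q=0$. Applying $\Pi$ and $R$ to this equation gives
\[
eJ(t)=\Lie_Xe+\Pi\Lie_Ye(t),\qquad e(t)=e-R\Lie_Ye(t)+Re(t)J(t).
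\]
Iterating the second identity, we find
\[
e(t)=\sum_{i<q}R^i\big(e-R\Lie_Ye(t)\big)J(t)^i .
\]
Since $Y$ is linear in $t$, an expansion of $e(t)$ with remainder $O_+(|t|^\ell)$ yields one of $J(t)$, and then of $e(t)$, with remainder of order $|t|^{\ell+1}$. The induction starts from (ii).
\end{proof}

\section{Primitive forms: minimality and first variation}

We now reduce $\Res$ to a finite dimensional Rumin complex \cite{Ru}, written with the operators $\pa_\pm$ of Tseng and Yau \cite{TY}.

Let $L=d\alpha\wedge$. A horizontal $k$-form $u$ with $k\le n$ is \emph{primitive} if $L^{n-k+1}u=0$. Let $P^k\subset C^k$ be the space of primitive elements. The pointwise Lefschetz decomposition is invariant under the flow. Hence $\bigoplus C^k$ is the direct sum of the spaces $L^iP^k$ with $0\le i\le n-k$, and $L^i$ is injective on $P^k$ in this range. For primitive $k$-forms we put
\[
\lara{u,v}=\lara{u,v}_\alpha=\alpha\wedge d\alpha^{n-k}\wedge u\wedge v .
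\]
Different Lefschetz types are orthogonal. Therefore $\int\lara{u,v}$ is a perfect pairing of $P^k$ with $P^k_*$, and $\Lie_X$ is antisymmetric for it.

For $u\in C^k$ write $du=d_0u+\alpha\wedge\Lie_Xu$ with $d_0u$ horizontal. Then $d_0$ commutes with $L$ and $\Lie_X$, and $d_0^2=-L\Lie_X$. If $u\in P^k$, then $L^{n-k+1}d_0u=0$, so that
\[
d_0u=\pa_+u+L\pa_-u,\qquad\pa_\pm u\in P^{k\pm1},
\]
where $P^{-1}=P^{n+1}=0$. Comparing Lefschetz components of $d_0^2u$ gives
\begin{equation}\label{rel}
\pa_+^2=\pa_-^2=0,\qquad \pa_-\pa_++\pa_+\pa_-=-\Lie_X\quad\text{on }P^k,\ k<n.
\end{equation}
On $P^n$ define $D=\Lie_X+\pa_+\pa_-$. Direct computation shows that
\begin{equation}\label{upper}
\begin{aligned}
d(\alpha\wedge L^{n-k}u)&=-\alpha\wedge L^{n-k+1}\pa_-u &&(u\in P^k),\\
d(u-\alpha\wedge\pa_-u)&=\alpha\wedge Du &&(u\in P^n).
\end{aligned}
\end{equation}
For $k<n$ let $r_k^+$ and $r_k^-$ be the ranks of $\pa_+:P^k\to P^{k+1}$ and $\pa_-:P^{k+1}\to P^k$. Let $r_n^+=r_n^-$ be the rank of $D$, and set $\delta_{-1}=0$.

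\begin{definition}
An admissible form is \emph{minimal} if $\min(r_k^+,r_k^-)=0$ for $0\le k\le n$.
\end{definition}

\begin{proposition}\label{lower}
For every admissible form, $r_k^+-r_k^-=\delta_k$ and
\[
\dim P^k\ge p_k:=c_k+\delta_{k-1}^++\delta_k^+,\qquad0\le k\le n.
\]
Equality holds for all $k$ if and only if $\alpha$ is minimal. In that case $\Lie_X=0$ on $\Res$ and \eqref{formula} holds. The minimal forms are an open set.
\end{proposition}

\begin{proof}
The spaces $\alpha\wedge L^iP^k$ with $i<n-k$, together with their images under $d$, span a subcomplex of $\Res$. It is acyclic, since the horizontal part of $d(\alpha\wedge L^iu)$ is $L^{i+1}u$. For the same reason the spaces $P^k$ and $\alpha\wedge L^{n-k}P^k$ form a complement. For $u\in P^k$ with $k<n$, \eqref{rel} gives $d(u-\alpha\wedge\pa_-u)=\pa_+u$. Together with \eqref{upper}, this identifies the quotient complex with
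\[
P^0\xrightarrow{\pa_+}\cdots\xrightarrow{\pa_+}P^n\xrightarrow{\ D\ }P^n\xrightarrow{\pa_-}\cdots\xrightarrow{\pa_-}P^0 .
\]
By Proposition \ref{cohom},
\[
\dim P^k=c_k+r^+_{k-1}+r_k^+=c_{2n+1-k}+r_{k-1}^-+r_k^- .
\]
Thus $r_k^+-r_k^-=\delta_k$ and $r_k^+=\delta_k^++\min(r_k^+,r_k^-)$. This proves the inequality and characterizes equality.

If $\alpha$ is minimal, then $\pa_+\pa_-$, $\pa_-\pa_+$ and $D$ vanish, and so does $\Lie_X$. By \eqref{order} the order is $\sum_{k\le n}(-1)^{n-k}(n+1-k)p_k$, which is \eqref{formula}. Finally $\dim\Res=2\sum(n+1-k)\dim P^k$ is upper semicontinuous and the $p_k$ are locally constant. This gives openness.
\end{proof}

We next describe what happens if the minimal forms are not dense.

\begin{definition}\label{persist}
An admissible form $\alpha$ is \emph{persistently orthogonal} if there are linearly independent $\omega_m\in P^{k_m}$ and nonzero $\omega_{*m}\in P_*^{k_m}$, where $1\le m\le m_0$ and $m_0\ge1$, with the following property. For every family \eqref{family} they extend to families $\omega_m(t)\in P^{k_m}(\alpha_t)$ and $\omega_{*m}(t)\in P_*^{k_m}(\alpha_t)$ which have expansions, are annihilated by $\Lie_{X_t}$, and satisfy
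\begin{equation}\label{orth}
\sum_m\lara{\omega_m(t),\omega_{*m}(t)}_{\alpha_t}=0\quad\text{as a current on }M^\circ .
\end{equation}
\end{definition}

\begin{proposition}\label{first}
Let $\U$ be a nonempty open subset of a conformal class, consisting of admissible forms which are not minimal. Then $\U$ contains a persistently orthogonal form.
\end{proposition}

\begin{proof}
By Proposition \ref{pert}(i) we may shrink $\U$ so that all $\dim\Res^k$, and hence all $\dim P^k$, are constant. By part (ii), $\pa_\pm$ and $D$ then have continuous matrices. Shrinking again, we may assume that all their products of length at most $2\dim\Res$ have constant rank in each degree.

\emph{The first variation.} Let $\alpha\in\U$ and $\alpha_t=(1+tf)^{-1}\alpha$. For $u\in P^k(\alpha_t)$ let $\bar u=\iota_X(\alpha\wedge u)$. This is the $X$-horizontal form with the same restriction to $H$ as $u$, and it is primitive. For small $t$ the maps
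\[
I_tu=\Pi\bar u,\qquad I_t'u=\Pi\big((1+tf)^{-(n+1-k)}\bar u\big)
\]
are isomorphisms $P^k(\alpha_t)\to P^k$. With $G_fu=\Pi(fu)$ we have
\[
I_t'I_t^{-1}=1-(n+1-k)\,tG_f+O(t^2).
\]
The form $\pa_+^tu$ is the primitive part of $du|_H$, which depends only on $u|_H$ and on $H$. Hence $I_t\pa_+^t=\pa_+I_t$. Moreover
\[
\Pi(\alpha_t\wedge d\alpha_t^{n-k}\wedge u)=\alpha\wedge L^{n-k}I_t'u .
\]
Applying $\Pi$ to the first identity \eqref{upper} for $\alpha_t$ therefore gives $I_t'\pa_-^t=\pa_-I_t'$. The second identity gives $d(I_tu+\alpha\wedge\beta)=\alpha\wedge I_t'D^tu$ for some $\beta\in C^{n-1}$. Its horizontal part forces $\beta=-\pa_-I_tu$, and so $I_t'D^t=DI_t$. Thus, after conjugation by $I_t$, the derivatives at $t=0$ are
\begin{equation}\label{dot}
\begin{gathered}
\dot\pa_+=0,\qquad\dot D=G_fD,\\
\dot\pa_-=(n+1-k)G_f\pa_--(n-k)\pa_-G_f\quad\text{on }P^{k+1}.
\end{gathered}
\end{equation}

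\emph{A trace identity.} We construct a degree preserving endomorphism $W\neq0$ of $\bigoplus P^k$ such that
\begin{equation}\label{W}
\Lie_XW=W\Lie_X=0,\qquad\tr(G_fW)=0\quad\text{for all }f .
\end{equation}
For $k<n$ put $B_k=\pa_-\pa_+$ on $P^k$ and $B_k'=\pa_+\pa_-$ on $P^{k+1}$. By \eqref{rel}, $\Lie_XB_k=-B_k^2$ and $\Lie_XB_k'=-B_k'^2$, so both operators are nilpotent. Since no form in $\U$ is minimal, one of the following cases holds throughout $\U$.

(a) Some pair $(B_k,B_k')$ is nonzero. Let $i$ be maximal with $(B_k^i,B_k'^i)\ne0$. Differentiating $\tr B_k^i=0$ by means of \eqref{dot} shows that
\[
W=(n+1-k)B_k^i\oplus\big(-(n-k)B_k'^i\big)
\]
satisfies \eqref{W}.

(b) All $B_k$ and $B_k'$ vanish, and $r_k^+r_k^-\ne0$ for some $k<n$. Then $\Lie_X=0$ on $P^k$, and differentiating $B_k=0$ gives $\pa_-G_f\pa_+=0$ on $P^k$. Take $W=\pa_+E\pa_-$ on $P^{k+1}$, where $E$ is a rank one endomorphism of $P^k$ for which $W\ne0$.

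(c) All $B_k$ and $B_k'$ vanish, and $D\ne0$. Then $D=\Lie_X$ is nilpotent. Take $W=D^i$ with $i$ maximal such that $D^i\ne0$, and differentiate $\tr D^i=0$.

\emph{Conclusion.} Choose a basis $(\omega_m)$ of the range of $W$ consisting of homogeneous forms, and write $Wu=\sum_m\big(\int\lara{u,\omega_{*m}}\big)\omega_m$ degree by degree. Then \eqref{W} says that $\omega_m$ and $\omega_{*m}$ are invariant, and that $\sum_m\int f\lara{\omega_m,\omega_{*m}}=0$ for all $f$.

This holds at every point of $\U$, in particular along any family \eqref{family} through a fixed $\alpha\in\U$. By Proposition \ref{pert}(iii) and the Lefschetz projections, $P^k(\alpha_t)$ and $P_*^k(\alpha_t)$ have bases with expansions. The matrices of the pairing and of $W(t)$ in these bases have expansions as well; in case (b) we keep the matrix of $E$ fixed. Since $W(t)$ has constant rank in each degree, Cramer's rule provides $\omega_m(t)$ and $\omega_{*m}(t)$ with expansions, whose values at $t=0$ do not depend on the family.
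\end{proof}

\section{Higher variations near a closed orbit}

This section contains the analytic core of the paper.

\begin{theorem}\label{core}
If $\alpha$ is admissible and $\Lambda$ is not a single orbit, then $\alpha$ is not persistently orthogonal.
\end{theorem}

The proof is given in Subsection \ref{proofcore}, after three preparatory subsections. Fix a closed orbit $\gamma$ and a small transversal $\Sigma$ meeting it once, with an embedded flow box $(-\tau_0,\tau_0)\times\Sigma$. Let $\kappa$ be the first return map. Choose coordinates $z=(x,y)\in\R^n\times\R^n$ on $\Sigma$ in which the local stable and unstable manifolds are $\{y=0\}$ and $\{x=0\}$, and in which the Euclidean norms are adapted to $d\kappa(0)$. Let $Q=\{|x|\le\delta,\ |y|\le\delta\}$ with $\delta$ small.

We regard primitive horizontal forms as sections of the primitive subbundle of $\bigwedge H^*\otimes\ob$, on which every contact vector field acts by Lie derivative. Invariant sections over the flow box correspond to primitive forms on the symplectic manifold $\Sigma$, and we also write $\lara{u,v}$ for $d\alpha^{n-k}\wedge u\wedge v$ on $\Sigma$. Components $u_I$ refer to a fixed real frame of homogeneous primitive forms. A sequence of currents on $\Sigma$ is called $O_\pm(1)$ if its product with a fixed cut-off function of the flow time is.

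\subsection{Cross coordinates}

Long orbit segments are described by Shilnikov's cross coordinates \cite{Sh}. We need them also along non-periodic orbits.

\begin{lemma}\label{cross}
Let $\kappa_0,\dots,\kappa_{T-1}$ belong to a family of local diffeomorphisms of $\R^n\times\R^n$ at $0$ which, together with their inverses, are bounded in $C^\infty$ and preserve both axes. Assume that $d\kappa_m(0)=\operatorname{diag}(A_m,B_m)$ with $\|A_m\|,\|B_m^{-1}\|\le\theta_0<\theta<1$. If $\delta$ is small, then for each $(\xi,\eta)\in Q$ there is exactly one sequence $z_m=(x_m,y_m)\in Q$ with $z_{m+1}=\kappa_m(z_m)$, $x_0=\xi$ and $y_T=\eta$. It satisfies $|y_m|\le\theta|y_{m+1}|$ and, uniformly in $T$,
\[
\|x_m\|_{C^r(Q)}\le C_r\theta^m,\qquad\|y_m\|_{C^r(Q)}\le C_r\theta^{T-m}\qquad\text{for all }r.
\]
\end{lemma}

\begin{proof}
Since the axes are preserved, one step can be written as
\[
x_{m+1}=F_m(x_m,y_{m+1})\,x_m,\qquad y_m=G_m(x_m,y_{m+1})\,y_{m+1},
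\]
with matrices $F_m$, $G_m$ bounded in $C^\infty$, $F_m(0)=A_m$ and $G_m(0)=B_m^{-1}$. For an orbit in $Q$, the unknowns $\theta^{-m}x_m$ and $\theta^{m-T}y_m$ are therefore bounded by $\delta$. In these unknowns the system is a fixed point problem on the ball of radius $\delta$ for the supremum norm, with Lipschitz constant $\theta_0/\theta+O(\delta)<1$. All derivatives of the map are bounded independently of $T$. Hence so are the derivatives of its fixed point with respect to $(\xi,\eta)$.
\end{proof}

We write $z_0=(\xi,b(\xi,\eta))$ for the \emph{entrance} and $z_T=(a(\xi,\eta),\eta)$ for the \emph{exit} of the segment. Both maps are diffeomorphisms of $Q$ onto their images.

For a sequence $F=(F_T)$ in $C^\infty(Q)$, the notation $F=O(e^{CT})$ means that every derivative obeys this bound. Thus $a,b=O(\theta^T)$. We call $F$ \emph{regular} if $F=O(e^{CT})$ for some $C$. The use of one exponent for all derivatives is the $\mathcal G^\infty$-regularity of \cite{Ob}, applied to oscillatory integrals with parameter dependent phases in \cite{GHO}. We call $F$ \emph{separable} if for every $N$
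\[
F=\sum_{j=1}^{N'}A_j(\xi)B_j(\eta)+O(e^{-NT})
\]
with regular $A_j$, $B_j$ and with $N'$ independent of $T$. Separable sequences form an algebra which is closed under differentiation.

\begin{lemma}\label{sep}
Consider the orbit segments $z_0,\dots,z_{2T}$ of $\kappa$. The entries of $d\kappa^{2T}(z_0)$ and of its inverse are separable, and so are $G(z_0)$ and $G(z_{2T})$ for any fixed smooth function $G$.
\end{lemma}

\begin{proof}
Taylor's formula in $y$ gives the following rule: if $G(\xi,y)$ is regular and $v=O(\theta^T)$ is separable, then $G(\xi,v)$ is separable. The same holds for $G(v,\eta)$.

Apply Lemma \ref{cross} to the two halves of the segment. For $m\le T$ the point $z_m$ is a function of $(\xi,y_T)$, and for $m\ge T$ a function of $(x_T,\eta)$, with uniformly bounded derivatives. In particular $x_T=a'(\xi,y_T)$ and $y_T=b'(x_T,\eta)$ with $a',b'=O(\theta^T)$. Iterate these two equations, starting from $0$. By the rule the $j$-th iterate is separable, and it differs from $z_T$ by $O(\theta^{jT})$. Hence $z_T$ is separable.

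Now $z_0$ is a regular function of $(\xi,y_T)$. So are $d\kappa^T(z_0)=d\kappa(z_{T-1})\cdots d\kappa(z_0)$ and its inverse, since their derivatives of order $r$ are bounded by $C_rT^rC^T$. The second half is treated in the same way, and the rule completes the proof.
\end{proof}

For segments of length $2T$, the Jacobian matrices between the three coordinate systems $(\xi,\eta)$, $z_0$ and $z_{2T}$ are thus separable in both directions.

\subsection{An oscillatory integral}

Let $(\bk,\bl)$ be dual to $(x,y)$. A sequence $u=(u_T)$ of distributions is \emph{tame} if it is bounded in $\mathcal E'$ and $\hat u_T$ decreases rapidly in the cone $|\bl|\ge|\bk|$, uniformly in $T$. For small $\delta$ the set $E_+^*$ lies in $|\bl|\le|\bk|/2$ near $Q$. Hence the restriction to $\Sigma$ of an $O_+(1)$ sequence, cut off near $Q$, is tame. For $0\le\varepsilon\le1$ define the distribution $\T_\varepsilon(F,u)$ by
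\[
g\longmapsto\int F(\xi,\eta)\,u(\xi,\varepsilon b)\,g(\varepsilon a,\eta)\,d\xi\,d\eta .
\]

\begin{lemma}\label{osc}
Let $u$ be tame, let $a,b=O(\theta^T)$, and let $F=O(1)$ be supported in a fixed compact subset of the interior of $Q$. Then $\T_\varepsilon(F,u)=O_+(1)$ uniformly in $\varepsilon$, and for every $N$
\begin{equation}\label{taylor}
\T_1(F,u)=\sum_{|\mu|+|\nu|<N}\frac{(-\pa_x)^\mu}{\mu!\,\nu!}\,\T_0(Fa^\mu b^\nu,\pa_y^\nu u)+O_+(\theta^{NT}).
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of $\T_\varepsilon(F,u)$ at $(\bk,\bl)$ is
\[
(2\pi)^{-2n}\int\hat u(\bk',\bl')\int Fe^{i\Psi}\,d\xi\,d\eta\;d\bk'\,d\bl',
\]
with the phase $\Psi=\xi\cdot\bk'-\eta\cdot\bl+\varepsilon(b\cdot\bl'-a\cdot\bk)$. We have
\[
\nabla_{\xi,\eta}\Psi=(\bk',-\bl)+O(\theta^T)(|\bk|+|\bl'|),
\]
and all derivatives of $\Psi$ are $O(\varrho)$, where $\varrho=|(\bk,\bl,\bk',\bl')|$. Wherever $|\nabla\Psi|\gtrsim\varrho$, integration by parts shows that the inner integral decreases rapidly in $\varrho$.

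For large $T$ this applies when $|\bk'|\ge\max(|\bl'|,|\bk|+|\bl|)$. Where $|\bl'|\ge|\bk'|$, the factor $\hat u$ decreases rapidly. The remaining region contributes a fixed power of $1+|\bk|+|\bl|$. So the sequence is bounded in $\mathcal E'$.

Now let $|\bl|\ge c|\bk|$ with $c>0$. For $T\ge T(c)$ we have $|\nabla\Psi|\gtrsim\varrho$ when $|\bl'|\le|\bk'|+|\bl|$. On the complement, $\hat u$ decreases rapidly in $|\bl'|\gtrsim\varrho$. Hence the Fourier transform decreases rapidly in $|\bl|\ge c|\bk|$, uniformly in $T\ge T(c)$ and $\varepsilon$. The supports shrink to $\{x=0\}$, whose conormal bundle $\{x=0,\ \bl=0\}$ lies in $E_+^*$. This proves the first assertion.

Formula \eqref{taylor} is Taylor's formula in $\varepsilon$, justified by mollifying $u$. The integral remainder is estimated by the first assertion, since $Fa^\mu b^\nu=O(\theta^{NT})$ when $|\mu|+|\nu|=N$.
\end{proof}

We apply this to segments of length $2T$. Let $\F$ be a finite set of separable sequences which vanish for $\eta$ outside a fixed compact subset of $\{|\eta|<\delta\}$. A sequence of functions of the entrance point is \emph{of type $\F$} if it equals $\sum_{F\in\F}\beta_F(\xi)F(\xi,\eta)$, with $\beta_F\in C_c^\infty(\{|\xi|<\delta\})$ independent of $T$. Such functions are extended by zero to $\Sigma$. Their products and their $z$-derivatives of a given order are of a type depending only on $\F$.

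\begin{proposition}\label{rank}
Let $\Q$ be a differential operator of order at most $q$ on primitive forms over $\Sigma$, with coefficients of type $\F$.
\begin{itemize}
\item[(i)] There is $C=C(\F,q)$ such that $\kappa^{2T}_*\Q(u|_\Sigma)=O_+(e^{CT})$ if $u=O_+(1)$, and $\Q(\kappa^{2T})^*(u|_\Sigma)=O_-(e^{CT})$ if $u=O_-(1)$.
\item[(ii)] For every $N$ there are sequences of currents $w_1,\dots,w_{N'}$, conormal to $\{x=0\}$ and depending only on $\F$, $q$ and $N$, such that for each fixed $u\in\A_+$
\[
\kappa^{2T}_*\Q(u|_\Sigma)=\sum_{j=1}^{N'}\lambda_jw_j+O_+(e^{-NT})
\]
with scalars $\lambda_j=\lambda_j(\Q,u,T)$.
\end{itemize}
\end{proposition}

\begin{proof}
Pair $\kappa_*^{2T}\Q u$ with a test form and pass to cross coordinates. By Lemma \ref{sep}, its components are finite sums of terms $\T_1(\beta F,\pa^\nu u_I)$, where $\beta=\beta(\xi)$ is fixed and $F$ belongs to a finite set of separable sequences determined by $\F$. Lemma \ref{osc} gives the first half of (i). The second half follows by transposing $\Q$ and exchanging $x$ and $y$.

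For (ii), apply \eqref{taylor} to a sufficiently high order. Then replace each $Fa^\mu b^\nu$ by $\sum A_j(\xi)B_j(\eta)+O(e^{-NT})$, where the $B_j$ may be taken with compact support. It remains to observe that
\[
\T_0(\beta A_jB_j,u)=\Big(\int\beta A_j(\xi)\,u(\xi,0)\,d\xi\Big)\,\delta(x)B_j(y),
\]
and that the currents $\pa_x^\mu\delta(x)B_j(y)$ do not depend on $\beta$ or $u$.
\end{proof}

\subsection{Choice of the perturbation}

\begin{lemma}\label{jets}
Assume that $\Lambda\ne\gamma$, and let $0\ne\omega\in P^k$ satisfy $\Lie_X\omega=0$. Then for some $I$ and $\nu$ the distribution $\pa_y^\nu\omega_I(\cdot,0)$ has infinite support in $\{|x|<\delta\}$.
\end{lemma}

\begin{proof}
For every $z\in\Lambda$ choose a transversal $\Sigma_z$ with coordinates that straighten the local stable and unstable leaves, bounded in $C^\infty$ uniformly in $z$. For a large fixed $\tau_1$, the maps $\Sigma_z\to\Sigma_{\varphi_{\tau_1}z}$ defined by the flow satisfy the hypotheses of Lemma \ref{cross}.

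Suppose first that for every $z$ all derivatives of $\omega$ restrict to zero on $\{y=0\}\subset\Sigma_z$. Let $g$ be a test form supported close to $\Lambda$, and let $(\chi_i)$ be a fine finite partition of unity near $\Lambda$. By invariance, $\int\omega\wedge g$ is the sum of the $O(e^{CT})$ terms
\[
\int\Big(\prod_{m=0}^T\chi_{i_m}\circ\varphi_{m\tau_1}\Big)\,\omega\wedge\varphi_{T\tau_1}^*g .
\]
The support of a nonzero term contains a point of $\Gamma_+$. Up to time $T\tau_1$ its orbit stays close to the orbit of a point $z\in\Lambda$ on the same strong unstable leaf. The whole support is therefore covered by the flow time and the cross coordinates along the orbit of $z$. After integration in the flow time, the term becomes a sum of integrals $\int F\,\omega_I(\xi,b)\,d\xi\,d\eta$. By Lemma \ref{cross} and the Leibniz rule, $F=O(e^{CT})$ uniformly over all terms. In \eqref{taylor} only the remainder survives, so each term is $O(e^{CT}\theta^{NT})$ for every $N$. Letting $T\to\infty$ we find $\omega=0$ near $\Lambda$. By invariance $\omega=0$, a contradiction.

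Thus the derivatives of $\omega$ up to some order $q$ do not all vanish on some local stable leaf. Restriction depends continuously on the leaf in the $C^\infty$ topology, so the same is true for all nearby leaves. Since $\Lambda$ is a basic set other than a closed orbit, no local stable leaf is isolated, and the weak stable manifold of $\gamma$ meets $\Lambda$ in a dense set. We can therefore choose such a nearby leaf inside this manifold and disjoint from $\gamma$. Flowing forward, we obtain a point $x\ne0$ of
\[
\bigcup_{I,\ |\nu|\le q}\supp\pa_y^\nu\omega_I(\cdot,0).
\]
This set is mapped into itself by $\kappa$, so it is infinite.
\end{proof}

For a function $h$ on $\Sigma$, let $\Lie_h$ be the Lie derivative along its Hamiltonian field. The sign is chosen so that this field is the projection of $Y[h]$ when $h$ is extended by $Xh=0$.

\begin{lemma}\label{choice}
Assume that $\Lambda\neq\gamma$, and let $\omega_m,\omega_{*m}$ be as in Definition \ref{persist}. There are $\ell\ge0$ and $\F$ with the following property. For every $r$ there are real functions $h_{j,i}$ of type $\F$, where $1\le j\le\ell+1$ and $1\le i\le r$, such that $h_j=\sum_is_ih_{j,i}$ satisfy
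\begin{equation}\label{diag}
\sum_m\int_\Sigma h_{\ell+1}\lara{\Lie_{h_\ell}\cdots\Lie_{h_1}\omega_m,\omega_{*m}}=\sum_{i=1}^rd_is_i^{\ell+1},
\end{equation}
with $\min_i|d_i|$ bounded away from zero along an infinite set of $T$. The $h_{j,i}$ are supported in a compact set $K$ such that $K,\kappa K,\dots,\kappa^{2T}K$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Apply Lemma \ref{jets} to the reversed flow. We obtain $J$, $\mu$ and a real test function $\psi$, supported in an annulus $\theta\delta'<|\eta|<\delta'$ with $\delta'<\delta$, such that the numbers
\[
e_m=\int\pa_x^\mu\omega_{*m,J}(0,\eta)\,\psi(\eta)\,d\eta
\]
are not all zero. Then $\omega=\sum e_m\omega_m$ is nonzero, and homogeneous of the degree of the component $J$. Apply Lemma \ref{jets} to $\omega$. We obtain $I$, $\nu$ and real test functions $\sigma_1,\sigma_2,\dots$ with disjoint supports such that $\int\pa_y^\nu\omega_I(\xi,0)\sigma_i(\xi)\,d\xi\ne0$. By \eqref{taylor} with $N=1$, this nonzero number is the limit as $T\to\infty$ of
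\begin{equation}\label{limit}
\sum_m\int\sigma_i(\xi)\psi(\eta)\,\pa_y^\nu\omega_{m,I}(\xi,b)\,\pa_x^\mu\omega_{*m,J}(a,\eta)\,d\xi\,d\eta .
\end{equation}
Integrate by parts in the exit coordinates, and use the invariance of $\omega_{*m}$ to return to the entrance. Then \eqref{limit} becomes $\sum_m\int_\Sigma\lara{\Q_i\omega_m,\omega_{*m}}$. Here $\Q_i$ is a real, degree preserving differential operator of order at most $|\mu|+|\nu|$. Its coefficients are supported in $\supp\sigma_i\psi$, and by Lemma \ref{sep} they are of a type independent of $i$.

Take Darboux coordinates on $\Sigma$, and consider the \emph{words} $\Lie_{p_\ell}\cdots\Lie_{p_1}$, $\ell\ge0$, in which the $p_j$ are monomials of degree one or two. Their combinations with smooth coefficients form an algebra. The linear monomials show that it contains all scalar differential operators. The quadratic ones then show that it contains the pointwise action of $\mathfrak{sp}(2n,\R)$. The spaces of primitive $k$-covectors, $0\le k\le n$, are absolutely irreducible and pairwise inequivalent representations. By the density theorem, the algebra contains every degree preserving differential operator.

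Consequently $\Q_i=\sum_wg_{w,i}\,w$. The sum runs over a finite set of words independent of $i$ and $T$, and the functions $g_{w,i}$ are of a fixed type and supported in $\supp\sigma_i\psi$. For each $i$ and each large $T$, one of the words contributes a fixed fraction of \eqref{limit} in absolute value. By the pigeonhole principle there is a single word $w=\Lie_{p_\ell}\cdots\Lie_{p_1}$ which, for every $r$, does so for $r$ indices $i$ simultaneously along an infinite set of $T$. Relabel these indices as $1,\dots,r$.

Choose $\tilde\sigma_i=1$ near $\supp\sigma_i$ with disjoint supports, and $\tilde\psi=1$ near $\supp\psi$ with support in the annulus. Put
\[
h_{j,i}=p_j\,\tilde\sigma_i(\xi)\tilde\psi(\eta)\quad(j\le\ell),\qquad h_{\ell+1,i}=g_{w,i}.
\]
Then \eqref{diag} holds. Let $K$ be the union of the supports of the $\tilde\sigma_i\tilde\psi$. If $z$ and $\kappa^mz$ both lie in $K$ with $1\le m\le2T$, the orbit of $z$ stays in $Q$ for $2T+m$ steps. Hence
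\[
|y(\kappa^{2T}z)|\le\theta^m|y(\kappa^{2T+m}z)|<\theta\delta',
\]
which contradicts $z\in K$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}\label{proofcore}

Suppose that $\alpha$ is persistently orthogonal, and apply Lemma \ref{choice}. The number $r$ will be fixed at the end, and $T$ runs through the infinite set provided by the lemma. If $\ell=0$, then \eqref{diag} contradicts \eqref{orth} at $t=0$. So $\ell\ge1$.

\paragraph{The perturbation.}
Let $V\subset\Sigma$ be a small neighborhood of $K$. Follow each orbit from time $\tau_0$ before $V$ until time $\tau_0$ after $\kappa^{2T}V$. These segments fill an embedded tube, with projection $\pi$ onto $V$. Extend the $h_j$ to the tube by $Xh_j=0$.

Choose smooth functions $\chi_0,\dots,\chi_{\ell+2}$ on the tube which increase from $0$ to $1$ along each orbit, with disjoint transition regions occurring in this order. We take $\chi_0$ to be a fixed function of the flow time in the first passage through the flow box, with transition before $V$. Likewise $\chi_{\ell+2}$ is a fixed function of the flow time in the last passage, with transition after $\kappa^{2T}V$. Put $f_j=(X\chi_j)h_j$ for $1\le j\le\ell+1$, and
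\[
\alpha_t=(1+t_1f_1+\dots+t_\ell f_\ell)^{-1}\alpha .
\]
This is a family \eqref{family} with parameters $t_js_i$.

We suppress the index $m$. For $S\subset\{1,\dots,\ell\}$ let $\omega^S$ be the coefficient of $\prod_{j\in S}t_j$ in the expansion of $\omega(t)|_H$. It is a homogeneous polynomial of degree $|S|$ in $s$ with primitive coefficients in $\A_+$, and
\begin{equation}\label{rec}
\Lie_X\omega^S=-\sum_{j\in S}\Lie_{Y[f_j]}\omega^{S\setminus j}.
\end{equation}

\paragraph{Single passages and returns.}
For $A=\{j_1<\dots<j_p\}$ put $\Q_A=(-1)^p\Lie_{h_{j_p}}\cdots\Lie_{h_{j_1}}$. For $u\in\A_+$ and $A\ne\emptyset$ define
\begin{align*}
B_Au&=(-1)^p(1-\chi_{\ell+2})\,\Lie_{Y[\chi_{j_p}h_{j_p}]}\cdots\Lie_{Y[\chi_{j_1}h_{j_1}]}\,\pi^*(u|_V),\\
E_Au&=(X\chi_{\ell+2})\,\pi^*\Q_A(u|_V),
\end{align*}
and let $B_\emptyset u=u$. These currents belong to $\A_+$. If $u$ is invariant on the tube before the transition of $\chi_{\ell+2}$, then
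\begin{equation}\label{direct}
\Lie_XB_Au=-\sum_{j\in A}\Lie_{Y[f_j]}B_{A\setminus j}u-E_Au .
\end{equation}
Indeed, $[X,Y[\chi_jh_j]]=Y[f_j]$, and the earlier $\chi_j$ equal $1$ near the support of $\chi_{j_p}$. This produces the term $j=j_p$ and the term $E_Au$. The terms with $j\ne j_p$ vanish, because $f_j$ and $\chi_{j_p}$ have disjoint supports.

Define $v^S$ recursively by $\omega^S=\sum_{A\subset S}B_Av^{S\setminus A}$, so that $v^\emptyset=\omega$. Induction on $|S|$, using \eqref{rec} and \eqref{direct}, gives $\Lie_Xv^S=\sum_{A\ne\emptyset}E_Av^{S\setminus A}$. This equation also shows that $v^S$ has the invariance required in \eqref{direct}. By \eqref{RL},
\begin{equation}\label{return}
v^S=\Pi v^S+\sum_{\emptyset\ne A\subset S}RE_Av^{S\setminus A}.
\end{equation}
In the flow box, $E_Au$ is a fixed cut-off in time multiplied by $\kappa_*^{2T}\Q_A(u|_\Sigma)$. So Proposition \ref{rank} applies to the coefficient of each monomial in $s$.

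The same construction applies to $\omega_*(t)$ with time reversed. Replace $\chi_j$ by $\chi_j-1$, reverse the order of the factors, replace $1-\chi_{\ell+2}$ by $\chi_0$, and read $u$ on $\kappa^{2T}V$. We obtain $v_*^S$ satisfying the analogue of \eqref{return}, with sources in the transition region of $\chi_0$, to which the second half of Proposition \ref{rank}(i) applies. The single passage terms now lie upstream of $\supp f_{\ell+1}$, so $\omega_*^S=v_*^S$ near that set.

Test \eqref{orth} against $f_{\ell+1}$, near whose support $\alpha_t=\alpha$, and take the coefficient of $t_1\cdots t_\ell$. After integration along the orbits we get
\begin{equation}\label{identity}
\sum_m\ \sum_{A\sqcup S\sqcup S'=\{1,\dots,\ell\}}\int_\Sigma\big\langle\kappa_*^{2T}\big(h_{\ell+1}\Q_Av_m^S\big),\,v_{*m}^{S'}\big\rangle=0 .
\end{equation}
By \eqref{diag}, the terms with $S=S'=\emptyset$ add up to $(-1)^\ell\sum d_is_i^{\ell+1}$.

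\paragraph{The remaining terms.}
Fix $N$. Let $\I\subset\C[s]$ be the ideal, depending on $T$, generated by
\begin{itemize}
\item the coordinates of $\Pi v_m^S$ and $\Pi_*v_{*m}^S$, for $S\ne\emptyset$;
\item the coefficients $\lambda_j$ of Proposition \ref{rank}(ii) for $\Q_A\omega_m$ with $A\ne\emptyset$, and for $h_{\ell+1}\Q_A\omega_m$ with $|A|<\ell$.
\end{itemize}
The latter are formed monomial by monomial in $s$, with the same currents $w_j$. All generators are homogeneous, of degrees between $1$ and $\ell$. Their number is bounded by some $N_1$ which depends on $N$, but \emph{not on $r$ or $T$}, because $\F$ and $\ell$ do not depend on $r$.

For a homogeneous polynomial $u$ with coefficients in $\A_\pm$, write $u\equiv O_\pm(\varepsilon_T)$ if $u$ is congruent modulo $\I\cdot\A_\pm[s]$ to a homogeneous polynomial of the same degree with coefficients $O_\pm(\varepsilon_T)$. The operators in \eqref{return} are linear and depend polynomially on $s$, so they respect congruences. By the choice of $\I$ we have $E_S\omega\equiv O_+(e^{-NT})$. Induction in \eqref{return} and in its coresonant analogue, using Proposition \ref{rank}(i), now gives
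\[
v^S\equiv O_+(e^{(C-N)T})\quad(S\ne\emptyset),\qquad v_*^{S'}\equiv O_-(e^{CT})\quad(\text{all }S'),
\]
with $C$ independent of $N$ and $r$.

Consider a term of \eqref{identity} with $S\cup S'\ne\emptyset$. If $S\neq\emptyset$, we use these two estimates and Proposition \ref{rank}(i). If $S=\emptyset$, then $|A|<\ell$, and $\kappa_*^{2T}(h_{\ell+1}\Q_A\omega)\equiv O_+(e^{-NT})$ by the choice of $\I$. In both cases the term is congruent to a polynomial with coefficients $O(e^{(C'-N)T})$, where $C'$ is independent of $N$ and $r$. We fix $N>C'$. Then \eqref{identity} shows that
\[
\Theta(s)=\sum_{i=1}^rd_is_i^{\ell+1}+\Theta'(s)\in\I
\]
for a homogeneous polynomial $\Theta'$ of degree $\ell+1$ whose coefficients tend to $0$ as $T\to\infty$.

\paragraph{The contradiction.}
We use the elementary relation between the strength of a form and its singular locus (see \cite{AH}). Take $r=2N_1+1$. The generators of $\I$ have degree at most $\ell$, so
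\[
\Theta=\sum_{j=1}^{N_1}F_jG_j
\]
with $F_j$ and $G_j$ homogeneous of positive degree. These $2N_1<r$ forms have a common zero $s\in\C^r$ with $\max|s_i|=1$, and $\nabla\Theta(s)=0$. For an index $i$ with $|s_i|=1$ this gives
\[
(\ell+1)|d_i|=|\pa_{s_i}\Theta'(s)|\longrightarrow0,
\]
contrary to Lemma \ref{choice}. This proves Theorem \ref{core}.\qed

\section{The order of $\zeta$ at zero}

We can now combine the results of the two preceding sections.

\begin{theorem}\label{main}
The minimal forms are open in the set of admissible contact forms on $M$, and dense among the admissible forms of every conformal class. For every minimal form the resonance $0$ is semisimple in all degrees,
\[
\dim C^k=\dim C^{2n-k}=\sum_{0\le i\le k/2}\big(c_{k-2i}+\delta^+_{k-2i-1}+\delta^+_{k-2i}\big),\qquad0\le k\le n,
\]
and
\[
\ord_0\zeta=\sum_{k=0}^n(-1)^{n-k}\big((n+1-k)\,c_k+\delta_k^+\big),
\]
with $\delta_k$ as in \eqref{delta}. For a minimal form, all horizontal resonant forms at $0$ are closed if and only if $c_k=c_{2n+1-k}$ for all $k$. If this symmetry fails, then $d\ne0$ on $\bigoplus C^k$ whether or not $\alpha$ is minimal.
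\end{theorem}

\begin{proof}
If $\Lambda$ is a single orbit, the weights $\ob(\gamma)\tr\bigwedge^k\mathcal P_\gamma/|\det(1-\mathcal P_\gamma)|$ of its iterates converge exponentially, to $1$ for $k=n$ and to $0$ otherwise. By (R3), $\dim C^n=1$ and the other $C^k$ vanish. So $\alpha$ is minimal. In all other cases density follows from Proposition \ref{first} and Theorem \ref{core}.

Openness, semisimplicity and the two formulas follow from Proposition \ref{lower} and the Lefschetz decomposition. Finally, $d$ vanishes on $\bigoplus C^k$ exactly when all $r_k^\pm$ vanish. Since $r_k^+-r_k^-=\delta_k$, this gives the last two assertions.
\end{proof}

By Remark \ref{block}, the theorem applies to every locally maximal basic set of a Reeb flow, with no orientability assumption.

\begin{corollary}\label{finsler}
Let $(\Omega,g)$ be a compact connected oriented Riemannian manifold of dimension at least two, with negative curvature and strictly convex boundary, whose fundamental group is not cyclic. For an open and dense set of (not necessarily reversible) Finsler metrics in a $C^\infty$ neighborhood of $g$,
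\[
\ord_0\zeta=\epsilon+\sum_{i\ge1}(-1)^{i-1}\,i\,b_i(\Omega),
\]
where $\epsilon=1$ if $\chi(\Omega)=0$ and $\epsilon=0$ otherwise.
\end{corollary}

\begin{proof}
Let $\dim\Omega=n+1$ and $M=S^*\Omega$. The Liouville form is admissible with trivial $\ob$: the trapped set is basic \cite{Eb}, and the stable bundle is isomorphic to the oriented vertical bundle. Radial projection identifies the Finsler metrics near $g$ with a neighborhood of this form in its conformal class.

The set $\pa_-M$ is a disc bundle over $\pa\Omega$. Let $D^*\Omega$ be the unit disc bundle. The exact sequence of the triple $(D^*\Omega,M,\pa_-M)$ and the Thom isomorphism give
\[
\cdots\to H^{k-n-1}(\Omega)\to H^k(\Omega,\pa\Omega)\to H^k(M,\pa_-M)\to H^{k-n}(\Omega)\to\cdots .
\]
The map $H^{k-n-1}(\Omega)\to H^k(\Omega,\pa\Omega)$ can be nonzero only for $k=n+1$. There it is multiplication by $\pm\chi(\Omega)$, by the Poincar\'e--Hopf theorem. Lefschetz duality yields $c_k=c_{2n+1-k}=b_{n+1-k}(\Omega)$ for $k<n$, and $c_n=c_{n+1}=b_1(\Omega)+\epsilon$. All $\delta_k$ vanish, and Theorem \ref{main} gives the formula.
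\end{proof}

For a surface with nonempty boundary the order is $b_1=1-\chi$, in agreement with \cite{Ha}. For a $3$-manifold with nonempty boundary it is $b_1-2b_2+\epsilon$.

\begin{example}
Let $A\in SL(n,\mathbb Z)$ be hyperbolic with positive eigenvalues. The form $\alpha=d\tau+p\cdot dq$ descends to the mapping torus of the map $(q,p)\mapsto(Aq,{}^tA^{-1}p)$ of $\mathbb T^n\times\R^n$, and its Reeb field is $\pa_\tau$. The set $\Lambda=\{p=0\}$ is a locally maximal basic set with orientable stable bundle. If $A$ has $u$ expanding eigenvalues, then $u$ of the $p$-directions are contracted, and the Thom isomorphism gives $c_k=b_{k-u}(\Lambda)$.

(i) Let $n=3$, and let $A$ be the square of the companion matrix of $x^3-3x+1$, so that $u=2$. The Betti numbers of $\Lambda$ are $1,1,0,1,1$. Hence $c_2=c_3=c_5=c_6=1$, the other $c_k$ vanish, and $(\delta_0,\dots,\delta_3)=(0,1,-1,0)$. Every nearby contact form has non-closed horizontal generalized resonant forms at $0$. The generic order is $0$, whereas \eqref{closed} with $c_k$ in place of $b_k$ would give $-1$, and with $c_{2n+1-k}$ it would give $+1$. So the terms $\delta_k^+$ cannot be omitted.

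(ii) Let $n=2$. Then $c_1=c_2=c_3=c_4=1$, and the generic order is $-1$. For $\alpha$ itself,
\[
\zeta(\lambda)=\frac{\det(1-e^{-\lambda}A)}{(1-e^{-\lambda})^2}
\]
has order $-2$. So the restriction to generic forms cannot be omitted either.
\end{example}

\begin{remark}
The proofs allow $\pa M=\emptyset$. In that special case Poincar\'e duality gives $\delta_k=0$, and for connected $M$ with orientable stable bundle Theorem \ref{main} reduces to the statement of \cite[Conjecture 1]{CDDP}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AH} T. Ananyan and M. Hochster. Small subalgebras of polynomial rings and Stillman's conjecture. \emph{J. Amer. Math. Soc.} 33, 2020.
\bibitem{BO} U. Bunke and M. Olbrich. Group cohomology and the singularities of the Selberg zeta function associated to a Kleinian group. \emph{Ann. of Math.} 149, 1999.
\bibitem{CDDP} M. Ceki\'c, B. Delarue, S. Dyatlov and G. P. Paternain. The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds. \emph{Invent. Math.} 229, 2022.
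\bibitem{Co} C. Conley. \emph{Isolated Invariant Sets and the Morse Index}. CBMS Regional Conference Series 38, 1978.
\bibitem{DR} N. V. Dang and G. Rivi\`ere. Topology of Pollicott--Ruelle resonant states. \emph{Ann. Sc. Norm. Super. Pisa} 21, 2020.
\bibitem{De} B. Delarue. Distributional zero divisors with full support. arXiv:2608.24788.
\bibitem{DG} S. Dyatlov and C. Guillarmou. Pollicott--Ruelle resonances for open systems. \emph{Ann. Henri Poincar\'e} 17, 2016.
\bibitem{DG2} S. Dyatlov and C. Guillarmou. Afterword: Dynamical zeta functions for Axiom A flows. \emph{Bull. Amer. Math. Soc.} 55, 2018.
\bibitem{DZ16} S. Dyatlov and M. Zworski. Dynamical zeta functions for Anosov flows via microlocal analysis. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem{DZ17} S. Dyatlov and M. Zworski. Ruelle zeta function at zero for surfaces. \emph{Invent. Math.} 210, 2017.
\bibitem{Eb} P. Eberlein. Geodesic flows on negatively curved manifolds II. \emph{Trans. Amer. Math. Soc.} 178, 1973.
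\bibitem{FH} T. Fisher and B. Hasselblatt. \emph{Hyperbolic Flows}. European Mathematical Society, 2019.
\bibitem{Fr} D. Fried. Analytic torsion and closed geodesics on hyperbolic manifolds. \emph{Invent. Math.} 84, 1986.
\bibitem{GHO} C. Garetto, G. H\"ormann and M. Oberguggenberger. Generalized oscillatory integrals and Fourier integral operators. \emph{Proc. Edinb. Math. Soc.} 52, 2009.
\bibitem{GLP} P. Giulietti, C. Liverani and M. Pollicott. Anosov flows and dynamical zeta functions. \emph{Ann. of Math.} 178, 2013.
\bibitem{GB} Y. Guedes Bonthonneau. Flow-independent anisotropic spaces, and perturbation of resonances. \emph{Rev. Un. Mat. Argentina} 61, 2020.
\bibitem{Ha} C. Hadfield. Zeta function at zero for surfaces with boundary. arXiv:1803.10982.
\bibitem{Ho} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, second edition, 1990.
\bibitem{HT} T. Humbert and Z. Tao. Generic twisted Pollicott--Ruelle resonances and zeta function at zero. arXiv:2602.12166.
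\bibitem{Ob} M. Oberguggenberger. \emph{Multiplication of Distributions and Applications to Partial Differential Equations}. Longman, 1992.
\bibitem{PP} S. J. Patterson and P. A. Perry. The divisor of Selberg's zeta function for Kleinian groups. \emph{Duke Math. J.} 106, 2001.
\bibitem{Ru} M. Rumin. Formes diff\'erentielles sur les vari\'et\'es de contact. \emph{J. Differential Geom.} 39, 1994.
\bibitem{Sh} L. P. Shilnikov. On a Poincar\'e--Birkhoff problem. \emph{Math. USSR-Sb.} 3, 1967.
\bibitem{TY} L.-S. Tseng and S.-T. Yau. Cohomology and Hodge theory on symplectic manifolds: II. \emph{J. Differential Geom.} 91, 2012.
\bibitem{We} T. Weich. On the support of Pollicott--Ruelle resonant states for Anosov flows. \emph{Ann. Henri Poincar\'e} 18, 2017.
\bibitem{WY} F. W. Wilson and J. A. Yorke. Lyapunov functions and isolating blocks. \emph{J. Differential Equations} 13, 1973.
\end{thebibliography}

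\end{document}
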